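\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\inv}{\mathrm{inv}}
\newcommand{\dinv}{\mathrm{dinv}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\up}[1]{\xrightarrow{\uparrow #1}}
\newcommand{\dn}[1]{\xrightarrow{\downarrow #1}}
\newcommand{\mk}[1]{\xrightarrow{\bullet #1}}

\begin{document}

\title[Folding rises into valleys]{Folding rises into valleys in the Delta conjecture}
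\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct an explicit bijection between the rise and valley models of the Delta Conjecture. It preserves dinv, area and the labels, as well as the returns of the path to the main diagonal, and it involves no cancellation. The bijection folds a path one diagonal at a time, and each intermediate stage gives a new formula for $\Delta'_{e_{n-1}}e_{n+k}$. We also prove that the valley model remains Schur positive when the numbers of decorated and undecorated steps on every diagonal are prescribed.
\end{abstract}

\maketitle

%
\section{Introduction}
%
\label{sec:introduction}

The Delta operators of Bergeron, Garsia, Haiman and Tesler \cite{BGHT99} act diagonally on the transformed Macdonald polynomials. The \emph{Delta Conjecture} of Haglund, Remmel and Wilson \cite{HRW18} expands the image of an elementary symmetric function in two ways,
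\begin{equation}
  \sum_{P \in \mathcal{R}_{n,k}} q^{\dinv(P)} t^{\area(P)} x^P
  \;=\; \Delta'_{e_{n-1}} e_{n+k} \;=\;
  \sum_{P \in \mathcal{V}_{n,k}} q^{\dinv(P)} t^{\area(P)} x^P .
  \label{e:delta}
\end{equation}
Both sums run over labelled Dyck paths with $n+k$ north steps, $k$ of which are decorated. On the left the decorations sit on rises and lower the area. On the right they sit on valleys and lower the dinv.

For $k=0$ this is the Shuffle Theorem of Carlsson and Mellit \cite{CM18}. The rise version was proved by D'Adderio and Mellit \cite{DM22} and by Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS23}. The valley version was proved in 2026 by Bai, Gu, Lin, Qiu and Zhang \cite{BGLQZ26}, as a case of the Theta Conjecture of Interdonato and Iraci \cite{II26}. Thus the two sums in \eqref{e:delta} are known to agree because each equals the middle term.

The problem of matching the two models by a bijection is as old as the conjecture, and it has been solved in special cases. When $q=0$ or $t=0$ the paths reduce to ordered multiset partitions, and the equality extends MacMahon's equidistribution of major index and inversion number. These cases were settled in \cite{RW15,Wil16,HRW18,Rho18}, and Benkart et al.\ \cite{BCH+18} gave a bijection for the statistic minimaj. To our knowledge, no bijection has been found that respects both $q$ and $t$.

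A second gap between the models concerns positivity. The rise sum splits into one LLT polynomial \cite{LLT97,HHLRU05} for each unlabelled path, and these are Schur positive by Grojnowski and Haiman \cite{GH07}. The valley sum has no evident decomposition of this kind, and for years even its symmetry was unknown. Shin \cite{Shi26} studied the symmetry of its slices. The identity \eqref{e:delta} gives Schur positivity only after all paths of a given area are added together.

In this paper, we close both gaps. Theorem~\ref{thm:main} gives, for all $n$ and $k$, a bijection
\begin{displaymath}
  \varphi = \phi_n \cdots \phi_2\,\phi_1 : \mathcal{R}_{n,k} \longrightarrow \mathcal{V}_{n,k}
\end{displaymath}
that preserves $\dinv$, $\area$ and $x^P$. It also preserves the spacing and the labels of the undecorated steps on the main diagonal, which \eqref{e:delta} does not record. It consists of at most $n(n+k)^2$ matchings of brackets and does not use the involution principle. Theorem~\ref{thm:slices} states that the valley sum is Schur positive when restricted to paths with prescribed numbers of decorated and undecorated steps on each diagonal. The bijection also derives the valley version from the rise version, but we make no claim of priority for that identity.

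\begin{figure}[ht]
  \centering
  \begin{tikzpicture}[scale=0.48]
    \begin{scope}
      \draw[gray!50] (0,0) grid (5,5); \draw[gray!50] (0,0)--(5,5);
      \draw[very thick] (0,0)--(0,3)--(2,3)--(2,5)--(5,5);
      \node at (.5,.5) {$1$}; \node at (.5,1.5) {$3$}; \node at (.5,2.5) {$5$};
      \node at (2.5,3.5) {$2$}; \node at (2.5,4.5) {$4$};
      \node at (-.4,1.5) {$*$}; \node at (-.4,2.5) {$*$};
    \end{scope}
    \node at (6.5,2.5) {$\stackrel{\phi_1}{\longrightarrow}$};
    \begin{scope}[shift={(8,0)}]
      \draw[gray!50] (0,0) grid (5,5); \draw[gray!50] (0,0)--(5,5);
      \draw[very thick] (0,0)--(0,2)--(1,2)--(1,4)--(4,4)--(4,5)--(5,5);
      \node at (.5,.5) {$1$}; \node at (.5,1.5) {$5$}; \node at (1.5,2.5) {$2$};
      \node at (1.5,3.5) {$4$}; \node at (4.5,4.5) {$3$};
      \node at (.6,3.5) {$*$}; \node at (3.6,4.5) {$\bullet$};
    \end{scope}
    \node at (14.5,2.5) {$\stackrel{\phi_2}{\longrightarrow}$};
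    \begin{scope}[shift={(16,0)}]
      \draw[gray!50] (0,0) grid (5,5); \draw[gray!50] (0,0)--(5,5);
      \draw[very thick] (0,0)--(0,2)--(1,2)--(1,3)--(2,3)--(2,4)--(4,4)--(4,5)--(5,5);
      \node at (.5,.5) {$1$}; \node at (.5,1.5) {$5$}; \node at (1.5,2.5) {$2$};
      \node at (2.5,3.5) {$4$}; \node at (4.5,4.5) {$3$};
      \node at (1.6,3.5) {$\bullet$}; \node at (3.6,4.5) {$\bullet$};
    \end{scope}
  \end{tikzpicture}
  \caption{\label{fig:fold}Folding two decorated rises ($*$) into two decorated valleys ($\bullet$).}
\end{figure}

The plan of the bijection is taken from Assaf \cite{Ass18}. Building on Foata's bijection \cite{Foa68} and its refinement in \cite{Ass08}, she reaches a partition from a single column by folding up one row at a time. Haglund's statistics make sense on every intermediate shape, a local bijection realizes each fold, and Schur positive classes are carried from the understood end of the chain to the other end. We fold diagonals in place of rows, again from the bottom up. After $j$ folds, the decorations below diagonal $j$ are valleys and those above it are still rises. These intermediate paths and our local move take the place of her shapes and her maps $\gamma_x$ and $\beta_x$.

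Several other ingredients have precedents. We encode paths by particles with weights of coloured $q$-boson type, as in \cite{BW22}. Our local move is a bijective form of a relation that exchanges the parameters of neighboring sites, in the spirit of Petrov \cite{Pet21}, and it resembles the uncrowding of set-valued tableaux \cite{Buc02}. The use of sheaves to prove positivity of LLT polynomials goes back to \cite{GH07}. The variety we use is modelled on the subsets of nilpotent matrices in Gagnon's realization of LLT polynomials \cite{Gag24}, and Gillespie and Griffin \cite{GG24} applied the same theorem of Borho and MacPherson to the case $t=0$.

Apart from that theorem and standard facts on equivariant cohomology, the two main results are proved from the definitions. Section~\ref{sec:paths} recalls the two models and introduces the paths between them. Section~\ref{sec:particles} translates these paths into particle histories. Section~\ref{sec:fold} gives the local move and the bijection, and Section~\ref{sec:slices} proves Schur positivity.

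%
\section{Decorated Dyck paths}
%
\label{sec:paths}

Fix $n \geq 1$ and $k \geq 0$, and set $N=n+k$. Labels are taken from $[m] = \{1,\ldots,m\}$, where $m$ is arbitrary, and $X$ denotes $x_1,\ldots,x_m$. We write $\chi(A)=1$ if the statement $A$ is true and $\chi(A)=0$ otherwise.

The \emph{height} of a lattice point $(x,y)$ is $y-x$. A \emph{Dyck path of size $N$} is a path of north and east steps from $(0,0)$ to $(N,N)$ through points of nonnegative height. A step of either kind that joins heights $a$ and $a+1$ lies on \emph{diagonal $a$}. Let $a_i$ be the diagonal of the $i$th north step. A \emph{labelled Dyck path} $P$ carries a label $w_i$ on its $i$th north step, with $w_{i-1}<w_i$ whenever $a_i = a_{i-1}+1$. Its monomial is $x^P = x_{w_1}\cdots x_{w_N}$.

\begin{definition}[\cite{HRW18}]
  For $i>1$, the $i$th north step is a \emph{rise} if $a_i = a_{i-1}+1$. It is a \emph{contractible valley} if $a_i<a_{i-1}$, or if $a_i = a_{i-1}$ and $w_{i-1}<w_i$. An \emph{inversion} is a pair $(i,i')$ with $i<i'$ such that either $a_i = a_{i'}$ and $w_i<w_{i'}$, or $a_i = a_{i'}+1$ and $w_i>w_{i'}$.
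  \label{def:HRW}
\end{definition}

The next definition contains both models and the stages between them.

\begin{definition}
  For $0 \leq j \leq n$, a \emph{$j$-folded path} is a labelled Dyck path of size $N$ with $k$ decorated north steps, each of which is a contractible valley on a diagonal less than $j$ or a rise on a diagonal greater than $j$. The set of these is $\mathcal{P}^{j}_{n,k}$. For $P \in \mathcal{P}^j_{n,k}$ with set of decorated valleys $\mathrm{DV}$, let
  \begin{align*}
    \area_j(P) &= \sum_{i \text{ undecorated}} a_i + \sum_{i \text{ decorated}} \min(a_i,j), \\
    \dinv(P) &= \#\{\text{inversions } (i,i') \text{ with } i \notin \mathrm{DV}\} - \#\mathrm{DV}.
  \end{align*}
  \label{def:folded}
\end{definition}

For example, writing each label with its diagonal as a subscript, the paths in Figure~\ref{fig:fold} are
\[ P_0 = 1_0\, 3_1^*\, 5_2^*\, 2_1\, 4_2, \qquad
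   P_1 = 1_0\, 5_1\, 2_1\, 4_2^*\, 3_0^{\bullet}, \qquad
   P_2 = 1_0\, 5_1\, 2_1\, 4_1^{\bullet}\, 3_0^{\bullet}, \]
and $P_j \in \mathcal{P}^j_{3,2}$. The inversions of $P_1$ have labels $(1,3)$ and $(5,3)$, so $\dinv(P_1) = 2-1 = 1$, while $\area_1(P_1) = 0+1+1+1+0 = 3$. The other two paths also have dinv $1$ and area $3$.

For $j=0$, Definition~\ref{def:folded} is the rise model $\mathcal{R}_{n,k}$ of \cite{HRW18}, in which decorated rises contribute no area. For $j=n$ it is the valley model $\mathcal{V}_{n,k}$, in which any $k$ contractible valleys are decorated and the area is $\sum a_i$. Indeed, the first north step on a diagonal is never a valley. A path in $\mathcal{V}_{n,k}$ or in $\mathcal{P}^n_{n,k}$ that reached diagonal $n$ would therefore have $n+1$ undecorated north steps, which is impossible.

A \emph{touch} is an undecorated north step on diagonal $0$. The \emph{touch word} lists the labels of the touches in order. Cut the path just before each touch. The \emph{touch composition} lists the numbers of undecorated north steps in the pieces. For example, each path in Figure~\ref{fig:fold} has touch word $1$ and touch composition $(3)$.

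The operator $\Delta'_f$ multiplies $\widetilde{H}_{\mu}(X;q,t)$ by the value of $f$ at the monomials $q^{c-1}t^{r-1}$, taken over the cells of $\mu$ in row $r$ and column $c$ with $(r,c) \neq (1,1)$. We need it only to state the following theorem, which is used only in Corollary~\ref{cor:folded}.

\begin{theorem}[\cite{DM22,BHMPS23}]
  We have $\Delta'_{e_{n-1}} e_{n+k} = \sum_{P \in \mathcal{R}_{n,k}} q^{\dinv(P)} t^{\area_0(P)} x^P$.
  \label{thm:rise}
\end{theorem}

%
\section{Particle histories}
%
\label{sec:particles}

We shall regard the columns of a path as particles and the labels as the times at which they move. The particles are $1,\ldots,n$. A \emph{state} is a sequence $h = (h_1,\ldots,h_n)$ of nonnegative integers, where $h_p$ is the \emph{height} of particle $p$. There are two kinds of moves.

\begin{definition}
  A \emph{climb} from $h$ is a pair $C=(J,M)$ of disjoint sets of particles. Those in $J$ \emph{jump} up by one, and all others \emph{rest}. The resting particles in $M$ are \emph{marked}. Let $\inv(C)$ be the number of pairs $p<p'$ with $h_p = h_{p'}$ such that either $p$ jumps and $p'$ rests, or $p$ rests and $p'$ is marked.

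  For $s \geq 1$, an \emph{$s$-drop} from $h$ is a set $D$ of particles of height $s+1$, which move down to height $s$. Let $\inv(D)$ be the number of pairs $p<p'$ with $h_p = s+1$ and $p' \in D$.
  \label{def:moves}
\end{definition}

The \emph{size} of a climb is $|J|+|M|$. A climb has $|M|$ \emph{decorations} and a drop has $|D|$ decorations. For a sequence of moves, we add the values of $\inv$ and the numbers of decorations. Put
\[ \rho(h) = (h_2+1,\ldots,h_n+1,h_1+1). \]

\begin{definition}
  A \emph{tour} is a sequence of moves with $k$ decorations that leads from a state $\alpha$ with $\alpha_1=0$ to $\rho(\alpha)$. A \emph{$j$-history} is a tour of the form
  \[ C_1, C_2, \ldots, C_m,\ D_N, D_{N-1}, \ldots, D_{j+1}, \]
  where each $C_w$ is a climb with all marks at heights in $\{1,\ldots,j\}$, and each $D_s$ is an $s$-drop.
  \label{def:history}
\end{definition}

For example, writing $\uparrow$, $\bullet$ and $\downarrow$ for jumps, marks and drops, and omitting empty moves,
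\begin{equation}
  012 \up{1} 112 \up{2} 122 \up{1} 222 \up{2} 232 \up{1} 332 \dn{1} 232 \dn{3} 231
  \label{e:example}
\end{equation}
is a $0$-history with $\inv = 0+0+0+1+1+0+1 = 3$.

A tour raises the sum of the heights by $n$, so it contains at most $N$ jumps. Particle $1$ starts at height $0$, and every other particle starts below the final height of its predecessor. Hence \emph{no height in a tour exceeds $N$}. In particular, an $N$-drop in a tour is empty.

\begin{proposition}
  There is a bijection from $\mathcal{P}^j_{n,k}$ to the set of $j$-histories with the following properties. Suppose $P$ corresponds to the history $T$ with initial state $\alpha$.
  \begin{enumerate}
  \item The exponent of $x_w$ in $x^P$ is the size of $C_w$.
  \item The touches of $P$ correspond, in order, to the particles $p_1<\cdots<p_r$ of initial height $0$. The touch composition is $(p_2-p_1,\ldots,n+1-p_r)$, and the $i$th touch has label $w$ if $p_i$ leaves height $0$ in $C_w$.
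  \item $\area_j(P) = \sum_p \alpha_p + \sum_{\mathrm{marks}} (\mathrm{height}-1) + j \sum_s |D_s|$.
  \item $\dinv(P) = \inv(T) + r - n$.
  \end{enumerate}
  \label{prop:encode}
\end{proposition}

\begin{proof}
  We construct $T$ in three reversible steps.

  First, delete each decorated valley together with the east step before it, and leave its label as a \emph{mark} at the resulting lattice point. A valley on diagonal $a$ leaves a mark at height $a+1 \in \{1,\ldots,j\}$. Call the new path $\overline{P}$. The labels $w_{i-1}$ and $w_i$ lie on one vertical line of $\overline{P}$ exactly when $i$ is a rise of $P$, or a decorated valley with $a_i=a_{i-1}$. These are exactly the cases in which the definitions require $w_{i-1}<w_i$. So the only condition on the labels of $\overline{P}$, marks included, is that they increase strictly along each vertical line.

  Second, call an east step a \emph{fall} if another east step follows it. For $a \geq 1$, the rises and falls on diagonal $a$ occur where the path crosses height $a$ upward and downward, so they alternate, beginning with a rise and ending with a fall. For $a>j$ they are the same in $P$ and $\overline{P}$, since only steps on diagonals less than $j$ were deleted. Move the decoration of each decorated rise to the next fall on its diagonal.

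  Third, $\overline{P}$ now has $n$ undecorated east steps, including its last step. Cut after each of them to obtain $n$ \emph{segments}. Segment $p$ consists of north steps from height $\alpha_p$ to height $\beta_p \geq \alpha_p$, then decorated falls down to height $\gamma_p \leq \beta_p$, and then one undecorated east step. Thus $\alpha_1=0$ and $\gamma = \rho(\alpha)$. A decorated fall ends above height $j$, so each mark lies on the vertical part of a unique segment, which may be a single point. In $C_w$, let particle $p$ jump if segment $p$ has a north step labelled $w$, and mark it if segment $p$ has a mark labelled $w$. Let $D_s = \{p : \gamma_p \leq s<\beta_p\}$, which is empty for $s \leq j$. This is a $j$-history. Conversely, the trajectories of the particles in any $j$-history form segments of this kind, so we have a bijection.

  Part (1) is immediate. Between consecutive visits of $\overline{P}$ to height $0$, each diagonal has equally many north and east steps, and the second step moves decorations within such a stretch and within a diagonal. So the undecorated north steps of $P$ and the undecorated east steps of $\overline{P}$ are equinumerous in each stretch and on each diagonal. This gives (2). It also gives (3), because the diagonals of the undecorated east steps add up to $\sum (\gamma_p-1) = \sum \alpha_p$.

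  For (4), fix a label $w$ and a height $s$. Let $c_p(s,w)$ count the north steps of segment $p$ that lie on diagonal $s-1$ with label less than $w$, or on diagonal $s$ with label greater than $w$. If $h$ and $h^+$ are the states before and after $C_w$, then
  \[ c_p(s,w) = \chi(h_p \geq s) - \chi(\alpha_p \geq s) + \chi(\beta_p>s) - \chi(h^+_p>s). \]
  Set $\alpha_{n+1}=0$, so that $\chi(\beta_p>s) = \chi(p \in D_s) + \chi(\alpha_{p+1} \geq s)$. We obtain
  \begin{equation}
    c_p(s,w) = \chi(h_p = h_p^+ = s) + \chi(p \in D_s) + \chi(\alpha_{p+1} \geq s) - \chi(\alpha_p \geq s).
    \label{e:count}
  \end{equation}

  Consider a decorated valley, recorded as a mark with label $w$ at height $s$ in segment $p'$. The inversions counted by $\dinv$ in which it is the second member number $\sum_{p<p'} c_p(s,w) + \chi(\alpha_{p'}<s)$, where the last term comes from its own segment. Since $D_s$ is empty and $\alpha_1<s$, by \eqref{e:count} this is one more than the number of particles $p<p'$ resting at height $s$ in $C_w$. After subtracting $\#\mathrm{DV}$, the decorated valleys thus contribute the pairs of the second kind in Definition~\ref{def:moves}.

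  The remaining inversions join two north steps of $\overline{P}$. A north step of segment $p'$ on diagonal $s$ with label $w$ is the first member of $\sum_{p>p'} c_p(s,w)$ of them. By \eqref{e:count}, this number is
  \[ \#\{p>p' : p \text{ rests at height } s \text{ in } C_w\} + \#\{p>p' : p \in D_s\} + \chi(s=0) - \chi(s<\gamma_{p'}). \]
  Sum over the north steps of $\overline{P}$. The first term gives the pairs of the first kind in Definition~\ref{def:moves}, the third gives $r$, and the fourth gives $-\sum_p \max(\gamma_p-\alpha_p,0)$.

  The second term counts, for each $s$ and each $p \in D_s$, the north steps on diagonal $s$ before segment $p$. North and east steps alternate on a diagonal, so their number is $\chi(\alpha_p>s)$ plus the number of east steps on diagonal $s$ before segment $p$. Segment $p'$ has such an east step exactly when $\gamma_{p'} \leq s+1 \leq \beta_{p'}$, that is, when particle $p'$ has height $s+1$ just before $D_s$. So the second term sums to $\sum_s \inv(D_s) + \sum_p \max(\alpha_p-\gamma_p,0)$. Since $\sum_p (\alpha_p-\gamma_p) = -n$, part (4) follows.
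\end{proof}

For example, \eqref{e:example} is the history of $P_0$, and part (4) reads $1 = 3+1-3$.

%
\section{Folding the rises}
%
\label{sec:fold}

A fold moves every drop from the end of a history to the beginning. We first show how one drop passes one climb. For sets of particles $A$ and $B$, write
\[ \pr{A}{B} = \#\{(p,p') \in A \times B : p<p'\}. \]

Fix $s \geq 1$ and states $h$ and $g$. Let $\mathcal{X}$ be the set of ways to go from $h$ to $g$ by a climb with no mark at height $s$ followed by an $s$-drop. Let $\mathcal{Y}$ be the set of ways to go from $h$ to $g$ by an $s$-drop followed by a climb with no mark at height $s+1$.

A particle with $h_p \notin \{s,s+1\}$ cannot drop in either order. It jumps if $g_p = h_p+1$, and it rests, marked or not, if $g_p=h_p$. The other particles fall into five sets according to $(h_p,g_p)$, and Figure~\ref{fig:types} lists all that they can do. If some particle fits none of these descriptions, then $\mathcal{X}$ and $\mathcal{Y}$ are both empty.

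\begin{figure}[ht]
  \centering\small
  \begin{tabular}{c|c|l|l}
    set & $(h_p,g_p)$ & in $\mathcal{X}$ & in $\mathcal{Y}$ \\ \hline
    $L$ & $(s,s)$ & rests, or jumps and drops & rests, may be marked \\
    $H$ & $(s+1,s+1)$ & rests, may be marked & rests, or drops and jumps \\
    $B$ & $(s+1,s)$ & rests, may be marked, drops & drops, rests, may be marked \\
    $U$ & $(s,s+1)$ & jumps & jumps \\
    $E$ & $(s+1,s+2)$ & jumps & jumps
  \end{tabular}
  \caption{\label{fig:types}The particles that start at height $s$ or $s+1$.}
\end{figure}

Apart from the marks at other heights, an element of $\mathcal{X}$ is therefore a free choice of a set $I \subseteq L$ of particles that jump and drop, and a set $M \subseteq H \cup B$ of marked particles. Likewise, an element of $\mathcal{Y}$ is a free choice of $I' \subseteq H$ and $M' \subseteq L \cup B$.

\begin{definition}
  The \emph{bracket word} of $(h,g)$ at $s$ has three parts.
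  \begin{itemize}
  \item The first has an opening bracket for each particle of $L \cup B$, in increasing order.
  \item The second has a bracket for each particle of $H \cup L$, in increasing order, which opens for $H$ and closes for $L$.
  \item The third has a closing bracket for each particle of $H \cup B$, in decreasing order.
  \end{itemize}
  Regard $(I,M)$ as a set of closing brackets, with $I$ in the second part and $M$ in the third. Regard $(I',M')$ as a set of opening brackets, with $I'$ in the second part and $M'$ in the first. The \emph{exchange} replaces each chosen closing bracket by the opening bracket that matches it, and keeps the marks at all other heights.
  \label{def:exchange}
\end{definition}

For example, take $s=2$ and the moves $232 \up{1} 332 \dn{1} 232$ from \eqref{e:example}. Here $L = \{1,3\}$, $H=\{2\}$ and $I=\{1\}$, and the bracket word is
\[ (_1 \ (_3 \ \big| \ )_1 \ (_2 \ )_3 \ \big| \ )_2 . \]
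The bracket $)_1$ matches $(_3$ in the first part. So the exchange gives an empty drop followed by $232 \mk{3} 232$.

\begin{lemma}
  The exchange is a bijection from $\mathcal{X}$ to $\mathcal{Y}$. It preserves $\inv$, the size of the climb, the number of decorations, and the set of particles jumping from each height other than $s$.
  \label{lem:exchange}
\end{lemma}

\begin{proof}
  Define the \emph{depth} of a bracket to be the excess of opening over closing brackets, measured just before it if it opens and just after it if it closes. There are $|L|+|B|+|H|$ brackets of each kind. The bracket of $p$ has depth $\pr{L \cup B}{p}$ in the first part, depth $\pr{H \cup B}{p}$ in the third part, and depth
  \[ e(p) = |B| + \pr{H}{p} + \pr{p}{L} \]
  in the second part, whether $p \in H$ or $p \in L$. All depths are nonnegative, so the word is balanced and the exchange is a bijection. We have $|I|+|M| = |I'|+|M'|$. Together with Figure~\ref{fig:types}, this proves every claim except the one about $\inv$.

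  Pairs of particles at heights other than $s$ and $s+1$ contribute equally to $\inv$ on both sides, so we ignore them. Put
  \[ \kappa = \pr{U}{L \cup B} + \pr{E}{H \cup B} + \pr{H \cup B}{B}. \]
  In $\mathcal{X}$, the jumps from height $s$, the jumps from height $s+1$ and the drop contribute
  \[ \pr{I \cup U}{L \setminus I} + \pr{E}{H \cup B} + \pr{H \cup B \cup I \cup U}{B \cup I}. \]
  Since $\pr{B}{I} + \pr{I}{B} = |B||I|$, this equals $\kappa + |B||I| + \pr{H}{I} + \pr{I}{L}$. Adding the marks, the total is
  \[ \kappa + \sum_{p \in I} e(p) + \pr{H \cup B}{M}. \]
  In $\mathcal{Y}$, the same three contributions are
  \[ \pr{I' \cup U}{L \cup B} + \pr{E}{H \setminus I'} + \pr{H \cup B \cup E}{B \cup I'}, \]
  which equals $\kappa + |B||I'| + \pr{H}{I'} + \pr{I'}{L}$. Adding the marks, the total is
  \[ \kappa + \sum_{p \in I'} e(p) + \pr{L \cup B}{M'}. \]
  Each total is $\kappa$ plus the sum of the depths of the chosen brackets, and matching brackets have equal depth.
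\end{proof}

\begin{definition}
  For $1 \leq j \leq n$, the \emph{fold} $\phi_j$ acts on a $(j-1)$-history in two stages.
  \begin{enumerate}
  \item \emph{Slide.} For $s = N, N-1, \ldots, j$ in turn, move the $s$-drop past $C_m,\ldots,C_1$ by successive exchanges.
  \item \emph{Wrap.} Remove the drops from the front. For $s = N-1,\ldots,j$ in turn, append the $(s+1)$-drop $\{p-1 : p \in D_s\}$ at the end, where $D_s$ is the removed $s$-drop.
  \end{enumerate}
  By Proposition~\ref{prop:encode}, we also regard $\phi_j$ as a map on $\mathcal{P}^{j-1}_{n,k}$.
  \label{def:fold}
\end{definition}

Figure~\ref{fig:slide} applies $\phi_1$ to \eqref{e:example}. The first line shows the result of sliding the $2$-drop. In the second line the $1$-drop has passed one climb, and in the third it has passed all five. The last line, obtained by wrapping, is the history of $P_1$.

\begin{figure}[ht]
  \begin{displaymath}
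    \begin{array}{l}
      012 \up{1} 112 \up{2} 122 \up{1} 222 \up{2} 232 \mk{3} 232 \dn{3} 231 \\[1ex]
      012 \up{1} 112 \up{2} 122 \up{1} 222 \up{2} 232 \dn{1,3} 131 \up{1} 231 \\[1ex]
      012 \dn{3} 011 \up{1} 111 \up{2} 121 \mk{3} 121 \up{2} 131 \up{1} 231 \\[1ex]
      011 \up{1} 111 \up{2} 121 \mk{3} 121 \up{2} 131 \up{1} 231 \dn{2} 221
    \end{array}
  \end{displaymath}
  \caption{\label{fig:slide}Sliding and wrapping the drops of $P_0$.}
\end{figure}

\begin{theorem}
  For $1 \leq j \leq n$, the fold $\phi_j$ is a bijection from $\mathcal{P}^{j-1}_{n,k}$ to $\mathcal{P}^{j}_{n,k}$ that takes $\area_{j-1}$ to $\area_j$ and preserves $\dinv$, $x^P$, the touch word and the touch composition. Consequently $\varphi = \phi_n \cdots \phi_1$ is a bijection from $\mathcal{R}_{n,k}$ to $\mathcal{V}_{n,k}$ that preserves all five statistics.
  \label{thm:main}
\end{theorem}

\begin{proof}
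  For $j \leq s \leq N+1$, let $\mathcal{Q}_s$ be the set of tours of the form
  \[ D_N, \ldots, D_s,\ C_1,\ldots,C_m,\ D_{s-1},\ldots,D_j \]
  with all marks at heights in $\{1,\ldots,j-1\} \cup \{s\}$. No tour reaches height $N+1$, so $\mathcal{Q}_{N+1}$ is the set of $(j-1)$-histories. Let $j \leq s \leq N$. Tours in $\mathcal{Q}_{s+1}$ have no mark at height $s$, and tours in $\mathcal{Q}_s$ have none at height $s+1$. Applying Lemma~\ref{lem:exchange} $m$ times shows that sliding the $s$-drop is a bijection from $\mathcal{Q}_{s+1}$ to $\mathcal{Q}_s$. So the slide is a bijection from $\mathcal{Q}_{N+1}$ to $\mathcal{Q}_j$. It preserves the initial state $\alpha$, the value of $\inv$, the size of each climb, the jumps from height $0$, and the marks below height $j$.

  In a tour in $\mathcal{Q}_j$, the drops lead from $\alpha$ to some state $\alpha'$, and the climbs lead from $\alpha'$ to $\rho(\alpha)$. A drop neither starts nor ends at height $0$, so $\alpha$ and $\alpha'$ vanish in the same positions. In particular, particle $1$ has height $0$ throughout the drops. Suppose $h_1=0$ and $D$ is an $s$-drop from $h$ to $g$. Then $\{p-1 : p \in D\}$ is an $(s+1)$-drop from $\rho(h)$ to $\rho(g)$. It has the same value of $\inv$, since $\rho$ keeps the order of all particles but the first. The wrapped drops thus lead from $\rho(\alpha)$ to $\rho(\alpha')$, and only the empty $N$-drop is discarded. We obtain a $j$-history with initial state $\alpha'$.

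  Conversely, the drops of a $j$-history end at heights at least $2$, and its final state has positive entries and last entry $1$. So throughout these drops all heights are positive and particle $n$ has height $1$. Applying $\rho^{-1}$ and moving the drops to the front inverts the wrap. Hence $\phi_j$ is a bijection.

  By parts (1), (2) and (4) of Proposition~\ref{prop:encode}, $\phi_j$ preserves $x^P$, the touch word, the touch composition and $\dinv$. Finally, let $d$ and $d'$ be the values of $\sum_s |D_s|$ before and after the fold. The new history has $d-d'$ marks at height $j$, and $\sum \alpha'_p = \sum \alpha_p - d'$. By part (3),
  \[ \area_j(\phi_j(P)) - \area_{j-1}(P) = -d' + (j-1)(d-d') + jd' - (j-1)d = 0. \qedhere \]
\end{proof}

A drop passes an empty climb unchanged. So $\varphi$ depends only on the relative order of the labels, and it is computed by at most $nN^2$ exchanges. Combining Theorems~\ref{thm:rise} and \ref{thm:main} gives a formula at every stage.

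\begin{corollary}
  For every $0 \leq j \leq n$, we have
  \begin{equation}
    \Delta'_{e_{n-1}} e_{n+k} = \sum_{P \in \mathcal{P}^j_{n,k}} q^{\dinv(P)} t^{\area_j(P)} x^P .
  \end{equation}
  Moreover, the sum over paths with a given touch word and touch composition is independent of $j$.
  \label{cor:folded}
\end{corollary}

The extended Delta Conjecture \cite{HRW18,QW20} allows an extra smallest label $0$, with $x_0=1$, on any north step but the first. Since $\varphi$ preserves the first label, it matches the extended models as well. Note also that $\varphi$ sends the labellings of a fixed rise-decorated path to a set of valley-decorated paths of constant area. These sets partition $\mathcal{V}_{n,k}$ into classes whose generating functions are single LLT polynomials.

%
\section{Schur positivity of slices}
%
\label{sec:slices}

Folding moves steps between diagonals, so the classes just described need not respect the diagonals of a valley-decorated path. We now consider classes that do.

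\begin{definition}
  Let $\mathbf{n} = (n_0,\ldots,n_d)$ be positive integers with sum $n$, and let $\mathbf{k} = (k_0,\ldots,k_d)$ be nonnegative integers with sum $k$. The \emph{slice} $\Val_{\mathbf{n},\mathbf{k}}(X;q)$ is the sum of $q^{\dinv(P)} x^P$ over all $P \in \mathcal{V}_{n,k}$ with $n_a$ undecorated and $k_a$ decorated north steps on diagonal $a$, for each $a$.
  \label{def:slice}
\end{definition}

Every valley-decorated path contributes to exactly one slice. For example, $\Delta'_{e_1}e_3$ has three slices, of areas $0$, $1$ and $2$:
\begin{gather*}
  \Val_{(2),(1)} = (1+q)s_{21} + (q+q^2)s_{111}, \\
  \Val_{(1,1),(1,0)} = s_{21} + (1+q)s_{111}, \qquad \Val_{(1,1),(0,1)} = s_{111}.
\end{gather*}
In larger cases many slices share the same area.

Let $u_{a,w}$ and $v_{a,w}$ be the numbers of undecorated and decorated north steps on diagonal $a$ with label $w$. These vanish unless $0 \leq a \leq d$. For $-1 \leq a \leq d$, put
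\[ R_{a,w} = \sum_{w'<w} u_{a,w'} + \sum_{w'>w} u_{a+1,w'} . \]
We write $\qbin{r}{i}$ for the $q$-binomial coefficient, with $\qbin{-1}{0}=1$. The following schedule formula is due to Haglund and Sergel \cite{HS21} for distinct labels and to Iraci and Vanden Wyngaerd \cite{IV21} in general. We include a proof in our notation.

\begin{proposition}[\cite{HS21,IV21}]
  The sum of $q^{\dinv(P)}$ over the valley-decorated paths with given arrays $u$ and $v$ is
  \begin{equation}
    \prod_{w=1}^{m} \left( \qbin{R_{-1,w}+u_{0,w}}{u_{0,w}} \prod_{a=0}^{d} \qbin{R_{a,w}+u_{a+1,w}-1}{u_{a+1,w}}\, q^{\binom{v_{a,w}}{2}} \qbin{R_{a,w}}{v_{a,w}} \right).
    \label{e:schedule}
  \end{equation}
  \label{prop:schedule}
\end{proposition}

\begin{proof}
  The history of a valley-decorated path has only empty drops. Summing \eqref{e:count} over all $p$ shows that $R_{a,w}$ particles rest at height $a+1$ in $C_w$. Any $v_{a,w}$ of them may be marked, and marking the $i$th adds $i-1$ to $\dinv$. This accounts for the factors that involve $v$.

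  It remains to count the unmarked paths $\overline{P}$. Build the word of pairs $(a_i,w_i)$ by inserting all copies of one pair $(a,w)$ at a time, in order of increasing $a$ and then decreasing $w$. Deleting the copies of the last pair from a valid word leaves a valid word, so every path arises once. Call an existing letter \emph{active} if it has diagonal $a$ and label greater than $w$, or diagonal $a-1$ and label less than $w$. There are $R_{a-1,w}$ active letters. A run of copies of $(a,w)$ may be placed directly after an active letter, or at the start if $a=0$, and nowhere else. Each copy forms an inversion with every active letter to its right and with no other letter. This gives the remaining factors.
\end{proof}

We remove the $-1$ from \eqref{e:schedule} as follows. Let $\epsilon_a = \chi(0 \leq a<d)$ and $r_{a,w} = R_{a,w}-\epsilon_a$. Call a pair of arrays $(u,v)$ with row sums $\mathbf{n}$ and $\mathbf{k}$ \emph{admissible} if $v_{a,w} \leq r_{a,w}$ for all $-1 \leq a \leq d$ and all $w$. For such a pair, set
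\[ b(v) = \sum_{a,w} \binom{v_{a,w}}{2}, \qquad
   g_{u,v}(q) = \prod_{w=1}^m \prod_{a=-1}^{d} \qbin{r_{a,w}+u_{a+1,w}}{u_{a+1,w}} \qbin{r_{a,w}}{v_{a,w}}, \]
and define
\[ W_{\mathbf{n},\mathbf{k}}(X;q) = \sum_{(u,v) \text{ admissible}} q^{b(v)} g_{u,v}(q) \prod_{a,w} x_w^{u_{a,w}+v_{a,w}} . \]

\begin{lemma}
  Fix $\mathbf{n}$, and let $z_0,\ldots,z_d$ be indeterminates. Summing over all $\mathbf{k} \in \mathbb{N}^{d+1}$, we have
  \[ \sum_{\mathbf{k}} \Val_{\mathbf{n},\mathbf{k}} \prod_{a=0}^d z_a^{k_a}
   = \prod_{a=0}^{d-1} \Big( \sum_{i \geq 0} e_i(X) z_a^i \Big) \cdot \sum_{\mathbf{k}} W_{\mathbf{n},\mathbf{k}} \prod_{a=0}^d (q^{\epsilon_a} z_a)^{k_a} . \]
  \label{lem:factor}
\end{lemma}

\begin{proof}
  Let $0 \leq a<d$. The first north step of $\overline{P}$ on diagonal $a+1$ is a rise, so there are labels $w'<w''$ on diagonals $a$ and $a+1$ of $\overline{P}$. Every $w$ satisfies $w'<w$ or $w<w''$, and hence $R_{a,w} \geq 1$. We may therefore restrict \eqref{e:schedule} to arrays $u$ with all $r_{a,w} \geq 0$. By the $q$-binomial theorem, the sum over $v_{a,w}$ then contributes
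  \[ \prod_{i=0}^{R_{a,w}-1} (1+q^i z_a x_w) = (1+z_a x_w)^{\epsilon_a} \prod_{i=0}^{r_{a,w}-1} (1+q^{i} q^{\epsilon_a} z_a x_w). \]
  Expand the last product by the same theorem and multiply over $a$ and $w$.
\end{proof}

We shall realize the coefficients of $W_{\mathbf{n},\mathbf{k}}$ as Betti numbers. Varieties are complex and coefficients are rational. For a linear algebraic group $G$ acting on $Z$, let $H_i^G(Z) = H_G^{-i}(Z,\mathbb{D}_Z)$ be the equivariant Borel--Moore homology, where $\mathbb{D}_Z$ is the dualizing complex \cite{BL94}. It has a long exact sequence for a closed invariant subvariety and its complement. If $Z$ is smooth of dimension $\delta$, then $H_i^G(Z) = H_G^{2\delta-i}(Z)$.

Let $\mathcal{N}$ be the variety of nilpotent endomorphisms of $\mathbb{C}^N$. For a weak composition $\mu = (\mu_1,\ldots,\mu_m)$ of $N$, put $d_{\mu} = \sum_w \binom{\mu_w}{2}$. Let $\widetilde{\mathcal{N}}_{\mu}$ be the variety of pairs $(\xi,F)$, where $F$ is a flag $0 = F_0 \subseteq \cdots \subseteq F_m = \mathbb{C}^N$ with $\dim F_w/F_{w-1} = \mu_w$ and $\xi F_w \subseteq F_{w-1}$. It is smooth of dimension $N^2-N-2d_{\mu}$, and its projection $\pi_{\mu}$ to $\mathcal{N}$ is proper.

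\begin{theorem}[\cite{BM83}]
  Let $\mathrm{IC}_{\lambda'}$ be the intersection complex of the closure of the nilpotent orbit whose Jordan type is conjugate to $\lambda$, and let $K_{\lambda,\mu}$ be the Kostka number. Then
  \[ R\pi_{\mu *} \mathbb{Q}\,[\dim \widetilde{\mathcal{N}}_{\mu}] \cong \bigoplus_{\lambda \vdash N} \mathrm{IC}_{\lambda'}^{\oplus K_{\lambda,\mu}} . \]
  \label{thm:BM}
\end{theorem}

These are perverse sheaves and $\GL_N$ is connected, so the isomorphism is equivariant. Suppose that a closed subgroup $G \subseteq \GL_N$ acts on a variety $Z$ and that $f : Z \to \mathcal{N}$ is equivariant. Put $Z_{\mu} = Z \times_{\mathcal{N}} \widetilde{\mathcal{N}}_{\mu}$. By base change, the dualizing complex of $Z_{\mu}$ pushes forward to $f^! R\pi_{\mu *}\mathbb{Q}[2\dim \widetilde{\mathcal{N}}_{\mu}]$ on $Z$. Therefore
\begin{equation}
  \dim H^G_{i-2d_{\mu}}(Z_{\mu}) = \sum_{\lambda \vdash N} K_{\lambda,\mu}\, c_{\lambda,i},
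  \qquad c_{\lambda,i} = \dim H_G^{N^2-N-i}(Z, f^! \mathrm{IC}_{\lambda'}),
  \label{e:springer}
\end{equation}
and the nonnegative integers $c_{\lambda,i}$ do not depend on $\mu$.

\begin{theorem}
  Every slice $\Val_{\mathbf{n},\mathbf{k}}(X;q)$ is symmetric, and its Schur coefficients lie in $\mathbb{N}[q]$.
  \label{thm:slices}
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:factor} and the Pieri rule, it suffices to prove this for $W_{\mathbf{n},\mathbf{k}}$. Fix a flag
  \[ 0 = V_{-1} \subseteq U_0 \subseteq V_0 \subseteq U_1 \subseteq \cdots \subseteq U_d \subseteq V_d = \mathbb{C}^N \]
  with $\dim U_a/V_{a-1} = n_a$ and $\dim V_a/U_a = k_a$, and let $G$ be its stabilizer. Set $U_{-1} = V_{-2} = 0$, $U_{d+1} = \mathbb{C}^N$ and $n_{d+1}=0$. Let $Z$ be the variety of tuples $(\xi,\psi_{-1},\ldots,\psi_d)$ such that $\xi \in \mathcal{N}$ and, for $-1 \leq a \leq d$,
  \begin{itemize}
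  \item $\xi U_{a+1} \subseteq V_a$, and $\psi_a$ is a linear map from $U_{a+1}/U_a$ to $\mathbb{C}^{n_{a+1}-\epsilon_a}$;
  \item the map $\theta_a : U_{a+1}/U_a \to (V_a/V_{a-1}) \oplus \mathbb{C}^{n_{a+1}-\epsilon_a}$ induced by $\xi$ and $\psi_a$ is injective.
  \end{itemize}
  The group $G$ acts on $Z$, and the projection to $\mathcal{N}$ is equivariant.

  We stratify $Z_{\mu}$ by the $G$-orbit of the flag $F$. The orbits are indexed by the pairs of arrays $(u,v)$ with row sums $\mathbf{n},\mathbf{k}$ and $\sum_a (u_{a,w}+v_{a,w}) = \mu_w$. Given $F$ in the orbit of $(u,v)$, choose a decomposition
  \[ \mathbb{C}^N = \bigoplus_{a,w} (A_{a,w} \oplus B_{a,w}), \qquad \dim A_{a,w} = u_{a,w}, \quad \dim B_{a,w} = v_{a,w}, \]
  that splits both flags. Thus $F_w$ is the sum of the summands with \emph{label} at most $w$. The fixed flag is obtained by adding the \emph{blocks} $A_a = \bigoplus_w A_{a,w}$ and $B_a = \bigoplus_w B_{a,w}$ in the order $A_0,B_0,A_1,B_1,\ldots$. The stratum is $G \times_{G_F} Z_F$, where $G_F$ is the stabilizer of $F$ and $Z_F \subseteq Z$ is defined by $\xi F_w \subseteq F_{w-1}$. These conditions force $\xi$ to be nilpotent. So $Z_F$ is an open subset of a vector space, and the stratum is smooth.

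  We first compute its equivariant cohomology. The group $G_F$ is the semidirect product of $\Lambda = \prod_{a,w} \GL(A_{a,w}) \times \GL(B_{a,w})$ with a unipotent group, so this cohomology is $H^*_{\Lambda}(Z_F)$. The entries of $\xi$ that do not occur in any $\theta_a$ form a vector space factor of $Z_F$, which we discard. What remains is the collection of restrictions of the $\theta_a$,
  \[ \theta_{a,w} : B_{a,w} \oplus A_{a+1,w} \longrightarrow \bigoplus_{w'<w} (A_{a,w'} \oplus B_{a,w'}) \oplus \mathbb{C}^{n_{a+1}-\epsilon_a} . \]
  Choose these in order of increasing $w$. The only condition on $\theta_{a,w}$ is that it be injective modulo the images of the $\theta_{a,w'}$ with $w'<w$. The quotient of its target by those images has dimension
  \[ n_{a+1} - \epsilon_a + \sum_{w'<w} (u_{a,w'} - u_{a+1,w'}) = r_{a,w} + u_{a+1,w} . \]
  Hence $Z_F$ is nonempty exactly when $(u,v)$ is admissible.

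  The factors of $\Lambda$ with label $w$ act trivially on the earlier choices, and they act on the $\theta_{a,w}$ freely, through the sources only. Modulo these factors, the space of choices for $\theta_{a,w}$ is homotopy equivalent to the variety of flags with successive quotients of dimensions $u_{a+1,w}$, $v_{a,w}$ and $r_{a,w}-v_{a,w}$. So the Borel construction of $Z_F$ is, up to homotopy, a tower of fibrations whose fibers are products of partial flag varieties. The fibers are simply connected and have only even cohomology, so the Serre spectral sequences degenerate. We conclude that $H^*_{\Lambda}(Z_F)$ vanishes in odd degrees and that
  \begin{equation}
    \sum_i \dim H^{2i}_{\Lambda}(Z_F)\, q^i = g_{u,v}(q).
    \label{e:poincare}
  \end{equation}

  Next we compute the dimension $\delta = \dim G/G_F + \dim Z_F$ of a nonempty stratum. Choose a basis adapted to the decomposition. Then $\dim G/G_F$ counts the ordered pairs $(y,y')$ of basis vectors in which $y$ has a weakly earlier block and a strictly larger label than $y'$. The free entries of $\xi$ correspond to the pairs in which $y$ has a strictly smaller label and lies in a strictly earlier block or in the same block $B_a$. Finally, $d_{\mu}$ counts the unordered pairs with equal labels. In these three counts together, every unordered pair of distinct basis vectors occurs once, except that a pair in the same block $B_a$ with different labels occurs twice. Adding the entries of the $\psi_a$, with $k_{-1}=0$, we get
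  \begin{equation}
    \delta + d_{\mu} = C - b(v), \qquad
    C = \binom{N}{2} + \sum_{a=-1}^d \left( \binom{k_a}{2} + (k_a+n_{a+1})(n_{a+1}-\epsilon_a) \right).
    \label{e:dimension}
  \end{equation}
  The constant $C$ depends only on $\mathbf{n}$ and $\mathbf{k}$.

  No stratum has odd homology, so the long exact sequences split and the Betti numbers of $Z_{\mu}$ are the sums of those of its strata. By \eqref{e:dimension}, the stratum of $(u,v)$ contributes $H_{\Lambda}^{2(i-b(v))}(Z_F)$ in homological degree $2(C-i)-2d_{\mu}$. By \eqref{e:poincare} and \eqref{e:springer}, the coefficient of $q^i x_1^{\mu_1} \cdots x_m^{\mu_m}$ in $W_{\mathbf{n},\mathbf{k}}$ is therefore
  \[ \dim H^G_{2(C-i)-2d_{\mu}}(Z_{\mu}) = \sum_{\lambda} K_{\lambda,\mu}\, c_{\lambda,2(C-i)} . \]
  This holds for every weak composition $\mu$, so $W_{\mathbf{n},\mathbf{k}} = \sum_{\lambda,i} c_{\lambda,2(C-i)}\, q^i s_{\lambda}(X)$.
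\end{proof}

Equivalently, the single variable $t$ on the valley side of \eqref{e:delta} can be replaced by two independent variables for each diagonal.

\begin{corollary}
  The polynomial
  \[ \sum_{P \in \mathcal{V}_{n,k}} q^{\dinv(P)} \prod_{i \text{ undecorated}} t_{a_i} \prod_{i \text{ decorated}} z_{a_i} \cdot x^P \]
  is symmetric in $X$, and its Schur coefficients lie in $\mathbb{N}[q,t_0,t_1,\ldots,z_0,z_1,\ldots]$.
  \label{cor:multi}
\end{corollary}

Two extensions remain open. Unlike the maps of \cite{Ass18}, the bijection $\varphi$ need not preserve the inverse descent set when the labels are distinct. For example, it sends $2_0\,4_1^*\,1_0\,3_1^*$ to $2_0\,3_0^{\bullet}\,1_0\,4_0^{\bullet}$. Read by diagonals from top to bottom and right to left, these give $3412$ and $4132$, with inverse descent sets $\{2\}$ and $\{2,3\}$. A version that did preserve this set would transfer dual equivalence moves to the valley model. In another direction, the Theta Conjecture \cite{II26,BGLQZ26} allows both kinds of decoration on all diagonals, whereas a folded path keeps them apart. Since Theta operators commute, its generating function is symmetric in the numbers of decorations of the two kinds. Theorem~\ref{thm:main} explains this when one of the numbers is zero.

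\begin{problem}
  Extend $\varphi$ to a bijection on labelled Dyck paths with both kinds of decoration that interchanges the numbers of decorated rises and decorated valleys and preserves the weights of \cite{II26}.
\end{problem}

\begin{thebibliography}{BGLQZ26}

\bibitem[Ass08]{Ass08}
S.~Assaf, \emph{A generalized major index statistic}, S\'em. Lothar. Combin. \textbf{60} (2008).

\bibitem[Ass18]{Ass18}
S.~Assaf, \emph{Toward the Schur expansion of Macdonald polynomials}, Electron. J. Combin. \textbf{25} (2018).

\bibitem[BGLQZ26]{BGLQZ26}
H.~Bai, F.~Gu, Z.~Lin, D.~Qiu, and M.~Zhang, \emph{A proof of the Theta conjecture}, arXiv:2611.12451.

\bibitem[BCH+18]{BCH+18}
G.~Benkart, L.~Colmenarejo, P.~E. Harris, R.~Orellana, G.~Panova, A.~Schilling, and M.~Yip, \emph{A minimaj-preserving crystal on ordered multiset partitions}, Adv. in Appl. Math. \textbf{95} (2018).

\bibitem[BGHT99]{BGHT99}
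F.~Bergeron, A.~M. Garsia, M.~Haiman, and G.~Tesler, \emph{Identities and positivity conjectures for some remarkable operators in the theory of symmetric functions}, Methods Appl. Anal. \textbf{6} (1999).

\bibitem[BL94]{BL94}
J.~Bernstein and V.~Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[BHMPS23]{BHMPS23}
J.~Blasiak, M.~Haiman, J.~Morse, A.~Pun, and G.~H. Seelinger, \emph{A proof of the Extended Delta Conjecture}, Forum Math. Pi \textbf{11} (2023), e6.

\bibitem[BM83]{BM83}
W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque \textbf{101--102} (1983), 23--74.

\bibitem[BW22]{BW22}
A.~Borodin and M.~Wheeler, \emph{Colored stochastic vertex models and their spectral theory}, Ast\'erisque \textbf{437} (2022).

\bibitem[Buc02]{Buc02}
A.~S. Buch, \emph{A Littlewood--Richardson rule for the $K$-theory of Grassmannians}, Acta Math. \textbf{189} (2002).

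\bibitem[CM18]{CM18}
E.~Carlsson and A.~Mellit, \emph{A proof of the shuffle conjecture}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[DM22]{DM22}
M.~D'Adderio and A.~Mellit, \emph{A proof of the compositional Delta conjecture}, Adv. Math. \textbf{402} (2022), 108342.

\bibitem[Foa68]{Foa68}
D.~Foata, \emph{On the Netto inversion number of a sequence}, Proc. Amer. Math. Soc. \textbf{19} (1968).

\bibitem[Gag24]{Gag24}
L.~Gagnon, \emph{A unipotent realization of the chromatic quasisymmetric function}, Algebra Number Theory \textbf{18} (2024).

\bibitem[GG24]{GG24}
M.~Gillespie and S.~T. Griffin, \emph{Cocharge and skewing formulas for $\Delta$-Springer modules and the Delta Conjecture}, Int. Math. Res. Not. (2024).

\bibitem[GH07]{GH07}
I.~Grojnowski and M.~Haiman, \emph{Affine Hecke algebras and positivity of LLT and Macdonald polynomials}, preprint, 2007.

\bibitem[HHLRU05]{HHLRU05}
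J.~Haglund, M.~Haiman, N.~Loehr, J.~B. Remmel, and A.~Ulyanov, \emph{A combinatorial formula for the character of the diagonal coinvariants}, Duke Math. J. \textbf{126} (2005).

\bibitem[HRW18]{HRW18}
J.~Haglund, J.~B. Remmel, and A.~T. Wilson, \emph{The Delta Conjecture}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[HS21]{HS21}
J.~Haglund and E.~Sergel, \emph{Schedules and the Delta Conjecture}, Ann. Comb. \textbf{25} (2021).

\bibitem[II26]{II26}
G.~Interdonato and A.~Iraci, \emph{The Theta Conjecture}, arXiv:2609.17744.

\bibitem[IV21]{IV21}
A.~Iraci and A.~Vanden Wyngaerd, \emph{A valley version of the Delta square conjecture}, Ann. Comb. \textbf{25} (2021).

\bibitem[LLT97]{LLT97}
A.~Lascoux, B.~Leclerc, and J.-Y. Thibon, \emph{Ribbon tableaux, Hall--Littlewood functions, quantum affine algebras, and unipotent varieties}, J. Math. Phys. \textbf{38} (1997).

\bibitem[Pet21]{Pet21}
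L.~Petrov, \emph{Parameter permutation symmetry in particle systems and random polymers}, SIGMA \textbf{17} (2021).

\bibitem[QW20]{QW20}
D.~Qiu and A.~T. Wilson, \emph{The valley version of the Extended Delta Conjecture}, J. Combin. Theory Ser. A \textbf{175} (2020).

\bibitem[RW15]{RW15}
J.~B. Remmel and A.~T. Wilson, \emph{An extension of MacMahon's equidistribution theorem to ordered set partitions}, J. Combin. Theory Ser. A \textbf{134} (2015).

\bibitem[Rho18]{Rho18}
B.~Rhoades, \emph{Ordered set partition statistics and the Delta Conjecture}, J. Combin. Theory Ser. A \textbf{154} (2018).

\bibitem[Shi26]{Shi26}
H.~Shin, \emph{Exchange identities and symmetric slices of the valley Delta conjecture}, arXiv:2606.14877.

\bibitem[Wil16]{Wil16}
A.~T. Wilson, \emph{An extension of MacMahon's equidistribution theorem to ordered multiset partitions}, Electron. J. Combin. \textbf{23} (2016).

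\end{thebibliography}

\end{document}
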